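\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\diag}{\operatorname{diag}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Rank one orbit closures with few zeros]{Algebraically primitive orbit closures of rank one in strata with few zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in genus $g\ge3$ every algebraically primitive orbit closure of rank one in a stratum with two zeros is a closed orbit. With $s$ zeros, the same holds when $g>s^2(s-1)^2/2$. Both statements follow from a bound, independent of the genus, on the degree of real multiplication in a degenerating family of eigenforms with at least two moduli.
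\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

An \emph{invariant subvariety} $\cM$ is the closure of a $\GL^+(2,\R)$-orbit in a stratum of abelian differentials. It is defined by real linear equations in period coordinates \cite{EM,EMM}, and it is algebraic \cite{Fil2}. Its \emph{field of definition} $K$ is the smallest field over which these equations can be written. Its \emph{rank} is half the dimension of the image of $T\cM$ in absolute cohomology. The \emph{rel leaves} of $\cM$ are the leaves of the foliation along which the absolute periods are constant. The product of the rank and $[K:\Q]$ is at most the genus $g$ \cite{Wri14}, and $\cM$ is \emph{algebraically primitive} when equality holds. An invariant subvariety of rank one is a closed orbit, and so gives a Teichm\"uller curve, exactly when its rel leaves are points.

In genus two, Calta \cite{Cal} and McMullen \cite{McM03,McM07} found infinitely many algebraically primitive invariant subvarieties of rank one that are not closed orbits. They are the eigenform loci in $\Omega\cM_2(1,1)$. Whether such subvarieties exist in any higher genus is an open problem. Eskin--Filip--Wright \cite{EFW} proved that each stratum contains only finitely many invariant subvarieties of rank one with $[K:\Q]\ge3$. Apisa--Aulicino \cite{AA} classified the algebraically primitive invariant subvarieties with $[K:\Q]=2$. For strata with two zeros, the problem was answered negatively by Apisa \cite{Api} in the hyperelliptic components, and by Ygouf \cite{Ygo2} in $\Omega\cM_3(3,1)$ and $\Omega\cM_3(2,2)^{\mathrm{odd}}$. As far as we know, the non-hyperelliptic components with two zeros were open for all $g\ge4$.

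In this paper we settle the problem in all strata with two zeros, and for any fixed number of zeros in large genus. One ingredient is the trace duality at a cusp, in the form in which Lee \cite{Lee} uses it to classify the algebraically primitive Teichm\"uller curves in $\Omega\cM_g(g-1,g-1)^{\mathrm{hyp}}$. Put
\[
 b(s)=\tfrac12\,s^2(s-1)^2,\qquad\text{so that}\quad b(2)=2.
\]

\begin{theorem}\label{thm:primitive}
Let $g\ge3$. Every algebraically primitive invariant subvariety of rank one in a stratum $\Omega\cM_g(m,n)$ is a closed orbit. The same is true in a stratum with $s$ zeros whenever $g>b(s)$.
\end{theorem}

With \cite{EFW}, it follows that for each $s$ there are only finitely many exceptions having $s$ zeros, over all genera $g\ge3$.

Algebraic primitivity is needed only in the last step. For any $\cM$ of rank one, the Jacobians have a factor $A$ of dimension $[K:\Q]$ with real multiplication by $K$ \cite{Fil1}.

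\begin{theorem}\label{thm:rankone}
Let $\cM$ be an invariant subvariety of rank one in a stratum with $s$ zeros. If $[K:\Q]>b(s)$, then $A$ is constant along the rel leaves of $\cM$, and these leaves are closed. In particular, in a stratum with two zeros, a rel leaf of $\cM$ can fail to be closed only if $K$ is quadratic.
\end{theorem}

The main step does not use the action of $\GL^+(2,\R)$. A \emph{family of eigenforms of degree $d$} consists of the following data:
\begin{itemize}
\item a family of smooth projective curves of genus $g\ge2$ over a smooth irreducible quasi-projective variety $B$;
\item a rational sub-variation of Hodge structure $V\subset H^1$ of rank $2d$;
\item an action on $V$, by self-adjoint endomorphisms, of a totally real field $K\subset\R$ of degree $d$.
\end{itemize}
Then $V_\R=\bigoplus_\sigma V_\sigma$, indexed by the embeddings of $K$. The summands have rank two and are orthogonal for the cup product. We write $V_1$ for the summand of the inclusion $K\subset\R$. The \emph{eigenforms} are the nonzero elements of $V_1^{1,0}$. The period map of $V$ is a map
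\[
 \Phi:B\longrightarrow Y=\Gamma\backslash\HH^d
\]
to a Hilbert modular variety. The family \emph{degenerates} if the closure of $\Phi(B)$ in $Y$ is not compact.

\begin{theorem}\label{thm:families}
Consider a degenerating family of eigenforms of degree $d$, each having at most $s$ distinct zeros. If $\dim\Phi(B)\ge2$, then $d\le b(s)$.
\end{theorem}

The genus two eigenform loci show that all three theorems are sharp for $s=2$. We do not expect the bound to be sharp for larger $s$. Theorem~\ref{thm:primitive} leaves open the strata with $b(s)\ge g$, apart from the cases in Proposition~\ref{prop:speeds}. Loci of covers of a Veech surface with a moving branch point satisfy the conclusion of Theorem~\ref{thm:rankone}. We do not prove that they are the only examples.

\subsection{Strategy of proof}

\begin{itemize}
\item In Section~\ref{sec:cusps} we cut $B$ down to a surface and compactify it. The degeneration then takes place along a configuration of curves.
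\item In Section~\ref{sec:duality} we apply trace duality at a point where two of these curves cross. The ratio $\lambda\in K$ of the two monodromy logarithms satisfies one linear equation for each cylinder.
\item In Section~\ref{sec:slopes} we show that for $d>b(s)$ all irrational ratios along one boundary curve span, together with $1$, the same plane in $K$.
\item In Section~\ref{sec:nonexistence} we follow this plane from curve to curve until the path closes up. This forces $\lambda$ to be quadratic, and Theorem~\ref{thm:families} follows.
\item In Section~\ref{sec:orbits} we deduce Theorems~\ref{thm:rankone} and~\ref{thm:primitive}.
\end{itemize}

\paragraph{\bf Sources of the method}
Lemma~\ref{lem:duality} is the orthogonality relation of \cite[Lemma~2.3]{Lee}, stated for an arbitrary dual graph. It goes back to the description of the boundary of the real multiplication locus by Bainbridge--M\"oller \cite{BM}. Lee combines it with an affine relation among the cylinders, obtained from the Harder--Narasimhan filtration, and uses the fact that such a relation is overdetermined once there are three cylinders. We also use an affine relation, but ours comes from a second monodromy operator, which is available in every stratum. In flat geometry, relations of this kind express Wright's rationality of cylinder deformations \cite{Wri15}. They have been used in rank one in \cite{LNW,Api,Ygo1}. Lemma~\ref{lem:balance} is Mumford's relation \cite{Mum}, and the closed path in Section~\ref{sec:nonexistence} is modeled on Hirzebruch's cusp cycles \cite{Hir}.

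\subsection{Cusps of families of eigenforms}\label{sec:cusps}

Until the end of Section~\ref{sec:nonexistence}, we fix a degenerating family of eigenforms with at most $s$ zeros and with $\dim\Phi(B)\ge2$. Let $Y^*$ be the Baily--Borel compactification of $Y$. It is projective, and $Y^*\setminus Y$ is a finite set of cusps.

\begin{proposition}\label{prop:model}
After pulling the family back to a suitable surface, we may assume that $B=\overline B\setminus D$, where $\overline B$ is a smooth projective surface and $D=\bigcup_iE_i$ is a simple normal crossing divisor, and that the following hold.
\begin{enumerate}
\item The curves, marked at the zeros of their eigenforms, extend to a family of stable pointed curves over $\overline B$.
\item The map $\Phi$ extends to a generically finite morphism $\overline B\to Y^*$.
\item Let $N_i$ be the logarithm of the monodromy on $V$ around $E_i$. Then $N_i\ne0$ for at least one $i$, and $\Phi$ maps every such $E_i$ to a cusp.
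\end{enumerate}
\end{proposition}

\begin{proof}
The map $\Phi$ is algebraic by Borel's theorem \cite{Bor}. Choose a smooth projective compactification of $B$ on which it extends to a morphism to $Y^*$. The preimage of the cusps is nonempty, and after a blow-up it contains a divisor. A general complete intersection surface meets this divisor, and $\Phi$ is generically finite on it.

On a dense open subset of this surface the number of zeros is constant. After a generically finite base change, the zeros become sections and the pointed family has a stable extension \cite{dJ}. Resolution of singularities now gives (1) and (2). Some point of $D$ still maps to a cusp.

Suppose that all local monodromies of $V$ at a point of $D$ are trivial. Then $\Phi$ lifts near this point to a map to $\HH^d$, and the lift extends holomorphically across $D$ with values in $\HH^d$. Such a point does not map to a cusp. Hence some $N_i$ is nonzero. For such an $i$ the monodromy has infinite order, so no point of $E_i$ maps to $Y$. As there are finitely many cusps, $\Phi(E_i)$ is one of them.
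\end{proof}

We call $E_i$ a \emph{cusp curve} if $N_i\ne0$. A \emph{crossing} is a point where two components of $D$ meet.

Let $p\in E_i\cap E_j$ be a crossing, with local equations $t_1=0$ for $E_i$ and $t_2=0$ for $E_j$. Each node $e$ of the fiber over $p$ has a local equation
\[
 uv=t_1^{m_e}t_2^{x_e},\qquad m_e,x_e\in\Z_{\ge0}.
\]
Let $\gamma_e$ be its vanishing cycle on a nearby smooth fiber $X$, with either orientation. Let $\gamma_e^*$ be the Poincar\'e dual class, so that $\langle\gamma_e^*,\eta\rangle=\eta(\gamma_e)$. The two local monodromies are multitwists. With a suitable sign convention, the Picard--Lefschetz formula reads
\begin{equation}\label{eq:PL}
 N_i\eta=\sum_em_e\,\eta(\gamma_e)\,\gamma_e^*,\qquad
 N_j\eta=\sum_ex_e\,\eta(\gamma_e)\,\gamma_e^*.
\end{equation}
The cycles with $m_e>0$ are the vanishing cycles at a general point of $E_i$. Together with their weights $m_e$, they are preserved by parallel transport along $E_i$.

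The fibers of $V$ are two-dimensional over $K$, and the monodromy lies in $\SL(2,K)$. The operators $N_i$ and $N_j$ are nilpotent and commute. Hence, if $E_i$ is a cusp curve, then
\[
 N_j=\lambda_pN_i\qquad\text{for a unique }\lambda_p\in K.
\]
We call $\lambda_p$ the \emph{slope of $p$ along $E_i$}. It does not depend on the choice of $X$.

\section{Consequences of trace duality and of the number of zeros}\label{sec:duality}

In this section $E_i$ is a cusp curve, and $X$ is a smooth fiber close to it. Choose a class $\alpha\in V_1\cap H^1(X,K)$ with $N_i\alpha\ne0$, and put
\[
 w_e=\alpha(\gamma_e)\in K.
\]
Up to signs and a common factor, the nonzero $w_e$ are the circumferences of the cylinders that are pinched. We call a vanishing cycle \emph{old} if $m_e>0$ and $w_e\ne0$.

\subsection{Trace duality}

\begin{lemma}\label{lem:duality}
Let $W=(\sigma(w_e))_{e,\sigma}$, where $e$ runs over the old cycles and $\sigma$ over the embeddings of $K$. Then $W^{\mathsf T}\diag(m_e)\,W$ is diagonal, with positive diagonal entries. As a consequence:
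\begin{enumerate}
\item the numbers $w_e$ attached to the old cycles span $K$ over $\Q$;
\item $\lambda_p\ge0$ for every crossing $p$ on $E_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conjugate class $\alpha^\sigma=\sigma\circ\alpha$ lies in $V_\sigma$. By \eqref{eq:PL}, the $(\sigma,\tau)$-entry of the matrix is
\[
 \sum_em_e\,\sigma(w_e)\tau(w_e)=\langle N_i\alpha^\sigma,\alpha^\tau\rangle .
\]
For $\sigma\ne\tau$ this vanishes, because $N_i$ preserves $V_\sigma$ and $V_\sigma\perp V_\tau$. For $\sigma=\tau$ it is positive, since $N_i\alpha\ne0$ implies that there is an old cycle. Thus $W$ has rank $d$, which gives (1).

Pairing $N_j\alpha=\lambda_pN_i\alpha$ with $\alpha$ gives
\[
 \lambda_p=\frac{\sum_ex_ew_e^2}{\sum_em_ew_e^2}\ge0. \qedhere
\]
\end{proof}

When there are exactly $d$ old cycles, the lemma says that $(m_ew_e)$ is a multiple of the basis that is trace-dual to $(w_e)$.

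\subsection{The graph at a crossing}

Let $p$ be a crossing on $E_i$. Cut $X$ along the vanishing cycles at $p$ that have $w_e\ne0$. Let $G_p$ be the graph whose vertices are the resulting pieces and whose edges are these cycles. We write $e^+$ and $e^-$ for the pieces on the left and on the right of $\gamma_e$.

\begin{lemma}\label{lem:vertices}
Every piece contains a zero of the eigenform. In particular, $G_p$ has at most $s$ vertices.
\end{lemma}

\begin{proof}
Put $\beta=N_i\alpha$. Then $\alpha,\beta$ is a real basis of $V_1$. On the smooth fibers near $p$ we may therefore normalize the eigenform so that
\[
 [\omega]=\alpha+\tau\beta,\qquad\tau\in\C.
\]
Complete the vanishing cycles at $p$ to a Lagrangian subspace of $H_1(X)$ by adding $A$-cycles on the components of the normalization of the fiber over $p$. By \eqref{eq:PL}, the class $\beta$ vanishes on this subspace. So the periods of $\omega$ on it are constant.

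The differentials normalized with respect to such a Lagrangian subspace extend to a frame of the Hodge bundle near $p$ (see \cite[Chapter~III]{Fay}). Hence $\omega$ extends over $p$, with residue $\pm w_e/2\pi\sqrt{-1}$ at the node $e$.

If $w_e\ne0$, then $\omega$ generates the relative dualizing sheaf at this node. On nearby fibers it has no zero in the neck around $\gamma_e$, and the direction field of $\omega$ has winding number zero along $\gamma_e$. By the Poincar\'e--Hopf formula, a piece $X'$ contains $-\chi(X')$ zeros, counted with multiplicity. This proves the lemma when $\chi(X')<0$. If $\chi(X')\ge0$, then $X'$ contains a marked point by stability, and the marked points are zeros.
\end{proof}

\begin{corollary}\label{cor:potential}
There is a real function $\rho_p$ on the vertices of $G_p$ such that
\begin{equation}\label{eq:potential}
 (x_e-\lambda_pm_e)\,w_e=\rho_p(e^+)-\rho_p(e^-)
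\end{equation}
for every edge $e$. It takes at most $s$ values.
\end{corollary}

\begin{proof}
We have $(N_j-\lambda_pN_i)\alpha=0$. By \eqref{eq:PL}, the cycle
\[
 \sum_e(x_e-\lambda_pm_e)\,w_e\,\gamma_e
\]
is null-homologous in $X$. It is supported on disjoint simple closed curves, so it is the boundary of a linear combination of the pieces. We take $\rho_p$ to be the coefficients of this combination. The last assertion follows from Lemma~\ref{lem:vertices}.
\end{proof}

From now on, the number of zeros enters only through the last sentence of Corollary~\ref{cor:potential}.

\section{The slopes along a cusp curve}\label{sec:slopes}

This section compares the slopes of different crossings on the same cusp curve. We write $\langle\,\cdots\rangle_\Q$ for a $\Q$-linear span in $K$.

\subsection{The sum of the slopes}

\begin{lemma}\label{lem:balance}
For every cusp curve $E_i$ we have $\sum_p\lambda_p=-E_i^2$, where $p$ runs over all crossings on $E_i$. In particular, this sum is rational.
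\end{lemma}

\begin{proof}
Let $U$ be a small regular neighborhood of $E_i$. The meridian $\mu$ of $E_i$ is central in $\pi_1(U\setminus D)$. So every loop in $U\setminus D$ acts on $V$ by an element of $\SL(2,K)$ that commutes with $N_i$. Such an element has the form $\pm\exp(tN_i)$ with $t\in K$.

The number $t$ defines a homomorphism $H_1(U\setminus D,\Z)\to K$. It sends $\mu$ to $1$. It sends the meridian $\mu_p$ of the other branch at $p$ to $\lambda_p$. The lemma now follows from the relation
\[
 (E_i^2)\,\mu+\sum_p\mu_p=0
\]
in $H_1(U\setminus D,\Z)$ \cite{Mum}.
\end{proof}

\begin{proposition}\label{prop:irrational}
Some crossing has an irrational slope along some cusp curve.
\end{proposition}

\begin{proof}
Suppose that all slopes are rational. Let $V_\Z=V\cap H^1(X,\Z)$. For a cusp curve $E_i$, the lattice $N_iV_\Z$ has finite index in $V_\Z\cap\ker N_i$, and both have rank $d$. Let $a_i>0$ be the $d$-th root of this index. It is unchanged by monodromy. For the other components of $D$, put $a_i=0$.

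At a crossing $p\in E_i\cap E_j$ on a cusp curve $E_i$, we have $N_j=\lambda_pN_i$ with $\lambda_p\in\Q_{\ge0}$. Hence $a_j=\lambda_pa_i$. The real divisor $Z=\sum_ja_jE_j$ is effective and nonzero. By Lemma~\ref{lem:balance},
\[
 Z\cdot E_i=a_i\Bigl(E_i^2+\sum_p\lambda_p\Bigr)=0
\]
for every cusp curve $E_i$. Thus $Z^2=0$.

Let $H$ be the pullback to $\overline B$ of an ample class on $Y^*$. Proposition~\ref{prop:model} gives $H^2>0$ and $H\cdot Z=0$. By the Hodge index theorem, $Z$ is numerically trivial. This is impossible for a nonzero effective divisor on a projective surface.
\end{proof}

\subsection{The plane of a cusp curve}

\begin{lemma}\label{lem:degree}
If $\lambda_p$ is irrational, then $\rho_p(e^+)\ne\rho_p(e^-)$ for every old cycle $e$. Moreover, $s\ge2$ and
\[
 d\le(s-1)\,[\Q(\lambda_p):\Q].
\]
\end{lemma}

\begin{proof}
For an old cycle we have $m_e>0$ and $w_e\ne0$, so the left side of \eqref{eq:potential} is nonzero. This proves the first assertion, and it shows that $s\ge2$. We also obtain
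\[
 w_e=\frac{\rho_p(e^+)-\rho_p(e^-)}{x_e-\lambda_pm_e}.
\]
Since $\rho_p$ takes at most $s$ values, all these numbers lie in a vector space of dimension at most $s-1$ over $\Q(\lambda_p)$. They span $K$ over $\Q$ by Lemma~\ref{lem:duality}.
\end{proof}

\begin{proposition}\label{prop:plane}
Assume that $d>b(s)$. Let $p$ and $q$ be crossings on the same cusp curve $E_i$, both with irrational slope. Then
\[
 \langle1,\lambda_p\rangle_\Q=\langle1,\lambda_q\rangle_\Q .
\]
\end{proposition}

\begin{proof}
Use parallel transport along $E_i$ to identify a fiber near $p$ with a fiber near $q$. We may then use the same class $\alpha$ at both points. The old cycles are the same at $p$ and $q$, with the same numbers $m_e$ and $w_e$. The graphs $G_p$ and $G_q$ may differ.

Define the \emph{type} of an oriented old cycle $e$ to be
\[
 \bigl((\rho_p(e^+),\rho_p(e^-)),\ (\rho_q(e^+),\rho_q(e^-))\bigr).
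\]
By Lemma~\ref{lem:degree}, each of the two pairs consists of distinct values. So there are at most $s^2(s-1)^2$ types. Reversing the orientation of $\gamma_e$ reverses both pairs. Up to this operation there are at most $b(s)$ types.

By Lemma~\ref{lem:duality}, there are $d>b(s)$ old cycles whose numbers $w_e$ are linearly independent over $\Q$. Two of them, say $e$ and $f$, have the same type once their orientations are suitably chosen. Equation \eqref{eq:potential} at $p$ then gives
\[
 (x_e-\lambda_pm_e)\,w_e=(x_f-\lambda_pm_f)\,w_f .
\]
Put $u=m_ew_e-m_fw_f$, which is nonzero. The last equation says that $\lambda_pu=x_ew_e-x_fw_f$. Hence $u$ and $\lambda_pu$ both lie in $\langle w_e,w_f\rangle_\Q$. They are linearly independent, so
\[
 \langle1,\lambda_p\rangle_\Q=u^{-1}\langle w_e,w_f\rangle_\Q .
\]
The same argument applies at $q$, with the same $e$, $f$ and $u$.
\end{proof}

For $s=2$ there are two types up to orientation, so three independent circumferences are enough.

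\section{Nonexistence for \texorpdfstring{$d>b(s)$}{d>b(s)}}\label{sec:nonexistence}

We now show that a slope cannot have large degree if its plane continues across every cusp curve.

\begin{proposition}\label{prop:quadratic}
If $d>b(s)$, then every irrational slope has degree two over $\Q$.
\end{proposition}

\begin{proof}
Let $p_0$ be a crossing with irrational slope $\lambda$ along a cusp curve $C_0$. The other component $C_1$ through $p_0$ is also a cusp curve, since $\lambda\ne0$. Put $P=\langle1,\lambda\rangle_\Q$. Fix a fiber $X$ near $p_0$, and let $N$ be the logarithm of the monodromy around $C_0$ on this fiber.

We construct cusp curves $C_0,C_1,C_2,\dots$, crossings $p_k\in C_k\cap C_{k+1}$, and a path in $B$ that starts near $p_0$ and runs along $C_k$ from $p_{k-1}$ to $p_k$. When transported back to $X$ along this path, the logarithm of the monodromy around $C_k$ will be $t_kN$, where:
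\begin{enumerate}
\item[(a)] $t_k>0$, and $t_k,t_{k+1}$ is a basis of $P$;
\item[(b)] $t_{k-1}$ and $t_{k+1}$ lie on opposite sides of the line $\Q t_k$ in $P$, for $k\ge1$.
\end{enumerate}
We start with $t_0=1$ and $t_1=\lambda$, which is positive by Lemma~\ref{lem:duality}.

Suppose that the construction has reached $C_k$, with $k\ge1$. The slope of $p_{k-1}$ along $C_k$ is $t_{k-1}/t_k$, which is irrational. By Proposition~\ref{prop:plane}, all slopes along $C_k$ lie in the plane
\[
 \langle1,t_{k-1}/t_k\rangle_\Q=t_k^{-1}P .
\]
Consider their images in the one-dimensional space $(t_k^{-1}P)/\Q$. These images sum to zero by Lemma~\ref{lem:balance}, and the image coming from $p_{k-1}$ is nonzero. So some crossing $p_k$ on $C_k$ gives an image of the opposite sign. Let $C_{k+1}$ be the other component through $p_k$. Then $t_{k+1}=\lambda_{p_k}t_k$ satisfies (a) and (b). This completes the construction.

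By (a), the vectors $t_k$ lie in an open half-plane of $P\otimes_\Q\R$, the one on which the linear extension of the inclusion $P\subset\R$ is positive. By (b), they always turn in the same direction. Therefore
\begin{equation}\label{eq:distinct}
 t_l/t_k\notin\Q\qquad\text{for }k\ne l .
\end{equation}

There are only finitely many crossings. So there are $k<l$ with $p_k=p_l$ and $C_k=C_l$, and hence $C_{k+1}=C_{l+1}$. The part of the path from $p_k$ to $p_l$ closes up to a loop in $B$. Its monodromy, transported to $X$, gives $h\in\SL(2,K)$ with
\[
 h(t_kN)h^{-1}=t_lN,\qquad h(t_{k+1}N)h^{-1}=t_{l+1}N .
\]
Conjugation by $h$ is $K$-linear, so it acts on the line $KN$ by the scalar $\eta=t_l/t_k$. By (a), we have $\eta P=P$. By \eqref{eq:distinct}, $\eta$ is irrational. As $1\in P$, it follows that $P=\langle1,\eta\rangle_\Q$ and that $\eta^2\in P$. Thus $P$ is a quadratic field, and it contains $\lambda$.
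\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:families}]
Suppose that $d>b(s)$. By Proposition~\ref{prop:irrational} there is an irrational slope, and by Proposition~\ref{prop:quadratic} it has degree two. Lemma~\ref{lem:degree} then gives $s\ge2$ and $d\le2(s-1)$. Since $2(s-1)\le b(s)$ for $s\ge2$, this is a contradiction.
\end{proof}

\section{Orbit closures of rank one}\label{sec:orbits}

Let $\cM$ be an invariant subvariety of rank one and genus $g\ge2$, in a stratum with $s$ zeros. Put $d=[K:\Q]$. We use two known results.
\begin{itemize}
\item $\cM$ is a quasi-projective variety \cite{Fil2}.
\item The field $K$ is totally real. The tautological plane $V_1=\R\operatorname{Re}\omega+\R\operatorname{Im}\omega$ is a flat subbundle of $H^1$ defined over $K$. Its $d$ Galois conjugates are pairwise orthogonal sub-variations of Hodge structure, and their sum $V$ is defined over $\Q$ \cite{Wri14,Fil1}.
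\end{itemize}

Label the zeros and add a level three structure. Let $\widetilde\cM$ be a component of the normalization of the preimage of $\cM$. It is smooth, because it is linear in period coordinates. The quotient $B=\widetilde\cM/\C^*$ carries a family of eigenforms of degree $d$ with $s$ zeros. The factor $A$ of the Jacobian is the abelian variety attached to $V$.

\begin{lemma}\label{lem:degenerates}
This family degenerates.
\end{lemma}

\begin{proof}
Every translation surface contains a cylinder \cite{Mas}. Take a surface in $\cM$ with a horizontal cylinder, and let $\gamma$ be its core curve. Along the Teichm\"uller ray that contracts the horizontal direction, the modulus of this cylinder tends to infinity. Hence the Hodge norm of $\gamma^*$ tends to zero, and so does the norm of its orthogonal projection to $V$.

This projection is a fixed rational class. It is nonzero, because $\omega(\gamma)\ne0$. On a compact subset of $Y$, the Hodge norms of the nonzero vectors of $V_\Z$ are bounded below. So the image of the ray lies in no compact subset of $Y$.
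\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rankone}]
By Theorem~\ref{thm:families} and Lemma~\ref{lem:degenerates}, we have $\dim\Phi(B)\le1$. Lift $\Phi$ locally to a map $(\tau_\sigma)_\sigma$ with values in $\HH^d$. For a suitable flat basis $\alpha,\beta$ of $V_1$, we can write
\[
 [\omega]=a\,(\alpha+\tau_1\beta)
\]
on $\widetilde\cM$. Since $\cM$ has rank one, $(a,\tau_1)$ is a submersion, and its level sets are the local rel leaves.

As $\Phi$ has rank one and $d\tau_1$ never vanishes, we have $d\tau_\sigma\wedge d\tau_1=0$ for all $\sigma$. Thus $\Phi$ is constant along the rel leaves, and so is $A$. Moreover, the images of the rel leaves in $B$ are exactly the connected components of the fibers of $\Phi$.

Let $F$ be such a component. The monodromy of $V$ along $F$ preserves a polarized integral Hodge structure, so it is finite. Hence $a$ has only finitely many branches on the preimage of $F$ in $\widetilde\cM$, and its level sets there are closed. The map $\widetilde\cM\to\cM$ is finite, so the rel leaves of $\cM$ are closed.

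For the last assertion, it remains to consider $K=\Q$. In that case $Y$ is a curve, so $\dim\Phi(B)\le1$ and the same argument applies.
\end{proof}

In dimension three, the number of zeros can be replaced by a smaller number. If $\dim\cM=3$, the rel direction is spanned by a single real vector $(r_1,\dots,r_s)$, defined up to scaling and up to adding a constant. Its entries are the speeds at which the zeros move along a rel leaf.

\begin{proposition}\label{prop:speeds}
Suppose that $\dim\cM=3$, and that the speeds $r_1,\dots,r_s$ take $k$ distinct values. Then the conclusion of Theorem~\ref{thm:rankone} holds whenever $d>b(k)$. In particular, in any stratum, it holds if $d\ge3$ and there are only two speeds.
\end{proposition}

\begin{proof}
It suffices to show that each function $\rho_p$ takes at most $k$ values. Sections~\ref{sec:slopes} and~\ref{sec:nonexistence} then apply with $k$ in place of $s$.

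The tangent space $T\cM$ is a flat subbundle of the cohomology relative to the zeros. Lift $\alpha$ to a class $\tilde\alpha\in T\cM$. Since the zeros are marked in Proposition~\ref{prop:model}, formula \eqref{eq:PL} also holds in relative cohomology. Therefore
\[
 (N_j-\lambda_pN_i)\,\tilde\alpha=\sum_e(x_e-\lambda_pm_e)\,w_e\,\gamma_e^*
\]
belongs to $T\cM$. Its absolute periods vanish, so it is a multiple of the rel vector.

By \eqref{eq:potential}, its value on a path joining two zeros is, up to a fixed sign, the difference of the values of $\rho_p$ on the pieces containing them. So on the piece containing the $\nu$-th zero, $\rho_p$ takes the value $c\,r_\nu+c'$, where $c$ and $c'$ do not depend on $\nu$. Every piece contains a zero by Lemma~\ref{lem:vertices}. Hence $\rho_p$ takes at most $k$ values.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:primitive}]
Here $d=g>b(s)$, and $V$ is all of $H^1$. By Theorem~\ref{thm:rankone}, the polarized Hodge structure on $H^1$ is constant along each rel leaf. By the Torelli theorem, the marked Riemann surface is locally constant along the leaf. The class $[\omega]$ is constant as well, and it determines $\omega$. So the rel leaves are points, and $\cM$ is a closed orbit. For two zeros, the condition $g>b(2)$ is $g\ge3$.
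\end{proof}

\end{document}
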